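\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Suslin's injectivity conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\eps}{\varepsilon}

\title{Suslin's injectivity conjecture is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

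\begin{document}

\begin{abstract}
Suslin's injectivity conjecture asserts that $H_d(\GL_n(F);\Q)\to H_d(\GL_{n+1}(F);\Q)$ is injective for every infinite field $F$. It is known when $n=1$ or $d\le n+1$. We prove that it fails for every other pair $(n,d)$, for example over $\C$. We also determine the infinite fields for which it holds: they are the algebraic extensions of $\Q$ and the fields of transcendence degree at most one over a finite field. The proof uses new characteristic classes for $\GL_n$ of a valued field.
\end{abstract}

\maketitle

\section{Introduction}

All groups are discrete, and all homology has rational coefficients. For a field $F$ and $n\geq1$, consider the stabilization map
\[
\sigma_{n,d}\colon H_d(\GL_n(F))\longrightarrow H_d(\GL_{n+1}(F)).
\]

\begin{conj}
For every infinite field $F$, all the maps $\sigma_{n,d}$ are injective.
\end{conj}

See \cite[Problem 4.13]{Sah}, \cite[Remark 7.7]{BY}, \cite[Conjecture 2]{dJ} and the introductions of \cite{GKRW,Mi2}. The best previous results are the following.
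\begin{itemize}
\item For $n=1$ the determinant gives a left inverse. For $d\le n$ the map is an isomorphism, by Suslin \cite[Theorem 3.4]{Su}.
\item For $d=n+1$ the map is injective. This is due to Sah \cite{Sah} and Elbaz-Vincent \cite{EV} for $n=2$, to Mirzaii \cite{Mi1} for $n=3$, and to Galatius, Kupers and Randal-Williams \cite[\S9]{GKRW} for all $n$. Mirzaii \cite{Mi2} studies refinements of this case in which only finitely many primes are inverted.
\item The conjecture holds for number fields, by Borel and Yang \cite[Corollary 7.6]{BY}; see \cite{KRS} for a recent application of their work. For global function fields it follows from Harder's theorem \cite{Ha}.
\end{itemize}
To our knowledge, no case with $n\ge2$ and $d\ge n+2$ had been decided for general fields. We show that all of these cases are false.

The \emph{Kronecker dimension} $\delta(F)\in\{0,1,2,\dots,\infty\}$ is $\operatorname{trdeg}(F/\F_p)$ in characteristic $p$, and $1+\operatorname{trdeg}(F/\Q)$ in characteristic zero.

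\begin{main}\label{A}
Let $F$ be a field with $\delta(F)\ge2$. If $n\ge2$ and
\[
d\ \ge\ \max\{\,n+2,\ 2n+1-\delta(F)\,\},
\]
then the kernel of $\sigma_{n,d}$ is infinite-dimensional. Its dimension is the cardinality of $F$.
\end{main}

The simplest counterexample is explicit. Let $F$ have characteristic zero and let $t\in F$ be transcendental over $\Q$. The four commuting matrices
\[
\diag(2,\tfrac12),\qquad \diag(3,\tfrac13),\qquad \diag(5,\tfrac15),\qquad \diag(t,t^{-1})
\]
define a homomorphism $\Z^4\to\GL_2(F)$. The image of the fundamental class of $\Z^4$ is nonzero in $H_4(\GL_2(F))$ and zero in $H_4(\GL_3(F))$.

Together with the known positive results, Theorem~\ref{A} determines both the fields and the pairs $(n,d)$ for which the conjecture is true.

\begin{main}\label{B}
\textup{(i)} An infinite field $F$ satisfies Suslin's injectivity conjecture if and only if $\delta(F)\le1$.

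\textup{(ii)} Let $\delta(F)=\infty$, for example $F=\R$, $\C$, $\Q_p$ or $\F_p((s))$. Then $\sigma_{n,d}$ is injective if and only if $n=1$ or $d\le n+1$.
\end{main}

In particular the theorem of Galatius, Kupers and Randal-Williams is sharp. One might still hope that a class which dies stably must die after a bounded number of steps. This also fails.

\begin{main}\label{C}
Let $n\ge2$, $d\ge n+2$ and $\delta(F)\ge\max\{2,n-1\}$. There is a class in $H_d(\GL_2(F))$ whose image is nonzero in $H_d(\GL_n(F))$ and zero in $H_d(\GL_{n+1}(F))$.
\end{main}

We also show that $H_{n+2}(\SL_n(\C))\to H_{n+2}(\SL_{n+1}(\C))$ is not injective for any $n\geq 2$ (Corollary~\ref{SL}). For an individual field with $2\le\delta(F)<\infty$, we leave open the range $n+2\le d\le 2n-\delta(F)$. We make no claim about the rank conjecture, or about the conjectures of \cite{Mi2} with non-rational coefficients.

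\subsection*{Method}
All our classes come from diagonal matrices. In Section~\ref{die} we show, by a calculation in $\GL_3$, that they die after one stabilization. The main work is to show that they are nonzero. For this we prove a criterion for a cohomology class of the diagonal torus over a valued field to extend to $\GL_n$ (Theorem~\ref{ext}). It uses the description of the building by norms, due to Goldman--Iwahori \cite{GI} and Bruhat--Tits \cite{BT}. From the norms we form an analogue of Rognes' common basis complex \cite{Ro}, and on it we use simplicial differential forms, as in Dupont \cite{Du}. Section~\ref{nonzero} applies the criterion to an explicit polynomial.

\subsection*{Quoted results}
Besides the results listed above and standard homological algebra, we use three facts.
\begin{itemize}
\item[(F1)] The groups $K_2(\Q)$ and $K_2(\F_p(s))$ are torsion \cite[\S11]{Mil1}, \cite[Theorem 2.3]{Mil2}.
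\item[(F2)] The real cohomology of $\SL_2(\Q)$ is the continuous cohomology of $\SL_2(\R)$ \cite[Theorem 2.1]{BY}. Hence $H_j(\SL_2(\Q))=0$ for $j>2$.
\item[(F3)] If $K$ is a global function field, then $H_j(\SL_n(K))=0$ for $j>0$. Indeed, for a finite nonempty set $\Sigma$ of places, $H_j(\SL_n(\mathcal O_\Sigma))=0$ for $0<j<(n-1)|\Sigma|$ by \cite{Ha}, and one passes to the union over $\Sigma$.
\end{itemize}
Theorem~\ref{A} in its lowest degree, which includes the example above, does not need (F2) or (F3).

\section{Classes that die after one stabilization}\label{die}

\subsection{Toral classes}
Let $T_n\subset\GL_n(F)$ be the diagonal subgroup. The Pontryagin product identifies $H_*(T_n)$ with the exterior algebra on $T_n\otimes\Q=\Q^n\otimes F^\times$ \cite[V.6.4]{Br}. For $\lambda\in\Q^n$ and $a\in F^\times$ write $\lambda(a)=\lambda\otimes a$. If $\lambda$ is integral, this is the class of $\diag(a^{\lambda_1},\dots,a^{\lambda_n})$. Let $\eps_1,\dots,\eps_n$ be the standard basis of $\Q^n$, and put
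\[
h=\eps_1-\eps_2,\qquad u=\eps_1+\eps_2,\qquad \one=\eps_1+\dots+\eps_n .
\]
For $x_1,\dots,x_d\in T_n\otimes\Q$, let $[x_1,\dots,x_d]\in H_d(\GL_n(F))$ be the image of $x_1\wedge\dots\wedge x_d$. We call linear combinations of such classes \emph{toral}. The bracket is multilinear and alternating. It is unchanged when one permutation of the $n$ coordinates is applied to all the $x_i$, because inner automorphisms act trivially on homology.

Block sum makes $\bigoplus_n H_*(\GL_n(F))$ an algebra, graded-commutative for the homological degree. Stabilization is multiplication by the class $\sigma\in H_0(\GL_1(F))$ of a point. We write $\kappa(a)\in H_1(\GL_1(F))$ and $\kappa(a,b)\in H_2(\GL_1(F))$ for the classes $a$ and $a\wedge b$.

Scalar multiplication $F^\times\times\GL_n(F)\to\GL_n(F)$ is a homomorphism. So each $a\in F^\times$ gives a linear operator $D_a\colon H_d(\GL_n(F))\to H_{d+1}(\GL_n(F))$, with
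\[
D_a[x_1,\dots,x_d]=[\one(a),x_1,\dots,x_d].
\]
Splitting $\one$ into its two blocks gives, for homogeneous toral classes $\xi$ and $\eta$,
\begin{equation}\label{leibniz}
D_a(\xi\eta)=(D_a\xi)\eta+(-1)^{\deg\xi}\,\xi\,(D_a\eta).
\end{equation}
Also $D_a\sigma=\kappa(a)$.

\subsection{A calculation in $\GL_3$}
Let $k$ be $\Q$ or $\F_p(s)$, and let $F$ be a field containing $k$.

\begin{lem}\label{global}
For $j\ge1$ and $a_1,\dots,a_j\in k^\times$, the class $[h(a_1),\dots,h(a_j)]$ is zero in $H_j(\GL_2(k))$.
\end{lem}

\begin{proof}
Exchanging the two coordinates multiplies the class by $(-1)^j$. This settles odd $j$. For even $j$ we use that the class comes from $H_j(\SL_2(k))$. If $j=2$, it vanishes stably, because $H_2(\SL(k))=K_2(k)\otimes\Q=0$ by (F1), and $H_2(\GL_2(k))\to H_2(\GL(k))$ is an isomorphism by \cite{Su}. If $j\ge4$, apply (F2) or (F3).
\end{proof}

\begin{prop}\label{rank3}
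Let $m\ge2$, let $a_1,\dots,a_m\in k^\times$ and let $t\in F^\times$. If $\lambda^1,\dots,\lambda^m,\mu\in\Q^3$ all have coordinate sum zero, then
\[
\Phi(\lambda^1,\dots,\lambda^m;\mu):=[\lambda^1(a_1),\dots,\lambda^m(a_m),\mu(t)]
\]
is zero in $H_{m+1}(\GL_3(F))$.
\end{prop}

\begin{proof}
Put $z^i=\one-3\eps_i$ for $i=1,2,3$. These vectors span the plane of coordinate sum zero, and $z^1+z^2+z^3=0$. The vectors $h=(1,-1,0)$ and $z^3=(1,1,-2)$ form a basis of this plane. In this basis the coefficient of $z^3$ in a vector $\lambda$ is $-\lambda_3/2$.

Take $\mu=z^3$ and expand every $\lambda^b$ in this basis. Consider a term that contains $h$ at least once. Up to sign, it is the image under the homomorphism
\[
\GL_2(k)\times F^\times\to\GL_3(F),\qquad (g,x)\mapsto\diag(xg,x^{-2}),
\]
of the cross product of a class from Lemma~\ref{global} with a class of $F^\times$. So this term is zero. Only the term with $z^3$ in every position remains. Put $Z=(-\tfrac12)^m\,\Phi(z^3,\dots,z^3;z^3)$. We have proved the case $i=3$ of
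\[
\Phi(\lambda^1,\dots,\lambda^m;z^i)=\lambda^1_i\cdots\lambda^m_i\;Z .
\]
The cases $i=1,2$ follow by permuting coordinates. Now take every $\lambda^b=z^3$ and sum over $i$. Since $\sum_i z^i=0$, we get $(2+(-2)^m)Z=0$. As $m\ge2$, it follows that $Z=0$. The $z^i$ span the plane, so $\Phi=0$.
\end{proof}

\begin{cor}\label{taudies}
Let $m\ge3$, $a_1,\dots,a_m\in k^\times$ and $t\in F^\times$. The class
\begin{equation}\label{tau}
\tau=[h(a_1),h(a_2),h(a_3),u(a_4),\dots,u(a_m),h(t)]\in H_{m+1}(\GL_2(F))
\end{equation}
satisfies $\sigma\tau=0$.
\end{cor}

\begin{proof}
In $\Q^3$ we have $u=\frac23\one+\frac13z^3$. Substitute this for each $u$ and expand. Each term is a multiple of a class obtained by applying some of the operators $D_{a_b}$, $b\geq4$, to a class that vanishes by Proposition~\ref{rank3}.
\end{proof}

\begin{rem}
For $F=k(t)$ and $m=3$ there is a quick way to see that $\tau$ can be nonzero. It is not needed later. Let $\GL_2(F)$ act on the tree of the $t$-adic valuation. Let $N$ be the stabilizer of the standard unoriented edge, and let $N^+$ be the subgroup preserving its orientation. The chain complex of the tree gives a connecting map $H_4(\GL_2(F))\to H_3(N;\Q^{\mathrm{or}})$. The homomorphism $N^+\to k^\times$, $g\mapsto g_{11}/g_{22}\bmod t$, is inverted by reversal of the edge. Inversion acts by $-1$ on $\Lambda^3(k^\times\otimes\Q)$. We therefore get a residue map
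\[
H_4(\GL_2(F))\longrightarrow\Lambda^3(k^\times\otimes\Q).
\]
The $h(a_i)$ fix the standard apartment and $h(t)$ translates it by two edges. So $\tau$ maps to $\pm16\,a_1\wedge a_2\wedge a_3$. For related computations with trees see Knudson \cite{Kn} and Wendt \cite{We}.
\end{rem}

\section{Characteristic classes from a valuation}\label{classes}

In this section $F$ is any field with a valuation $v\colon F\to\R\cup\{\infty\}$. It need not be discrete or complete. Let $U=\{x\in F: v(x-1)>0\}$ be the group of principal units. Fix
\begin{itemize}
\item additive maps $\varphi^1,\dots,\varphi^r\colon\R\to\Q$ (no continuity is required);
\item homomorphisms $\chi^a\colon F^\times\to\Q$ that vanish on $U$, indexed by $a$ in a finite set $S$.
\end{itemize}
We collect these into maps $\varphi\colon\R\to\Q^r$ and $\chi\colon F^\times\to\Q^S$. Note that $\chi(-1)=0$.

Let $\Lambda$ be the exterior algebra over $\Q$ on degree-one generators
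\[
\theta_i^\nu,\quad y_i^a\qquad(1\le i\le n,\ 1\le\nu\le r,\ a\in S).
\]
The symmetric group $\mathfrak S_n$ acts on the lower indices. To these generators we attach the homomorphisms $T_n\to\Q$ given on $g=\diag(g_1,\dots,g_n)$ by
\[
\theta_i^\nu(g)=\varphi^\nu(v(g_i)),\qquad y_i^a(g)=\chi^a(g_i).
\]
This defines a pairing of the degree $d$ part of $\Lambda$ with $H_d(T_n)$:
\[
\langle\psi_1\cdots\psi_d,\ x_1\wedge\dots\wedge x_d\rangle=\det(\psi_i(x_j)).
\]

\begin{dfn}
For $i\neq j$, let $\Lambda_{ij}$ be the quotient of $\Lambda$ by the relations $\theta_i^\nu=\theta_j^\nu$ for all $\nu$. An element $f\in\Lambda$ is \emph{admissible} if it is $\mathfrak S_n$-invariant and, for all $i\ne j$, its image in $\Lambda_{ij}$ lies in the subalgebra generated by all the $\theta_l^\nu$, the $y_l^a$ with $l\ne i,j$, and the sums $y_i^a+y_j^a$.
\end{dfn}

\begin{thm}\label{ext}
Let $f\in\Lambda$ be admissible and homogeneous of degree $d$. There is a linear map $I_f\colon H_d(\GL_n(F))\to\Q$ such that
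\[
I_f[x_1,\dots,x_d]=\langle f,\ x_1\wedge\dots\wedge x_d\rangle\qquad\text{for all }x_1,\dots,x_d\in T_n\otimes\Q.
\]
\end{thm}

We prove this by constructing an acyclic simplicial set with an action of $\GL_n(F)$, and an invariant cocycle on it.

\subsection{Norms and apartments}
A basis $\e=(e_1,\dots,e_n)$ of an $n$-dimensional $F$-vector space and a point $c\in\R^n$ determine a function
\[
\alpha\Big(\sum_i x_ie_i\Big)=\min_i\,\big(v(x_i)+c_i\big).
\]
By a \emph{norm} we mean a function of this form, and we say that $\e$ \emph{splits} $\alpha$. Norms satisfy $\alpha(xw)=v(x)+\alpha(w)$ and $\alpha(w+w')\ge\min\{\alpha(w),\alpha(w')\}$. The \emph{apartment} $A(\e)$ is the set of norms split by $\e$. We identify it with $\R^n$ by $c_i=\alpha(e_i)$. The next two lemmas are standard in the theory of buildings, but we include proofs.

\begin{lem}\label{convex}
Let $\e,\e'$ be bases, with $e_j'=\sum_i g_{ij}e_i$.
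\begin{enumerate}
\item $A(\e)\cap A(\e')$ is a closed convex polyhedron in $A(\e)$, possibly empty.
\item If $\alpha\in A(\e)\cap A(\e')$, then
\[
v(g_{ij})\ge\alpha(e_j')-\alpha(e_i),\qquad v(\det g)=\sum_j\alpha(e'_j)-\sum_i\alpha(e_i).
\]
\item Let $\alpha\in A(\e)$ and $w=\sum_l x_le_l\neq0$. If $\alpha(w)=v(x_i)+\alpha(e_i)$, then replacing $e_i$ by $w$ gives a basis that splits $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha\in A(\e)$ and $\alpha'\in A(\e')$ have coordinates $c$ and $c'$. By the ultrametric inequality, $\alpha\ge\alpha'$ if and only if $\alpha(e_j')\ge c_j'$ for all $j$. Hence $\alpha=\alpha'$ if and only if
\begin{equation}\label{ineq}
v(g_{ij})\ge c_j'-c_i\quad\text{and}\quad v\big((g^{-1})_{ji}\big)\ge c_i-c_j'\qquad\text{for all }i,j.
\end{equation}
So $A(\e)\cap A(\e')$ is a linear projection of a closed convex polyhedron in $\R^{2n}$. This gives (1). Expanding $\det g$ and $\det g^{-1}$ and using \eqref{ineq} gives (2). For (3), take $c'_i=\alpha(w)$ and $c'_l=c_l$ for $l\ne i$. Then \eqref{ineq} follows from $w=\sum_l x_le_l$ and $e_i=x_i^{-1}w-\sum_{l\ne i}(x_l/x_i)e_l$.
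\end{proof}

\begin{lem}\label{cover}
Let $\beta$ be a norm. Every apartment $A(\e)$ is contained in a finite union of apartments that contain $\beta$.
\end{lem}

\begin{proof}
We use induction on $n$. For $n=1$ there is only one apartment. Let $n>1$, let $\e'$ split $\beta$, and write $e_j'=\sum_i g_{ij}e_i$. Given $\alpha\in A(\e)$, choose $(i,j)$ minimizing
\[
v(g_{ij})+\alpha(e_i)-\beta(e_j').
\]
Then $g_{ij}\ne0$. Let $W_i$ be the span of the $e_l$ with $l\ne i$.

Minimality in the first index gives $\alpha(e_j')=v(g_{ij})+\alpha(e_i)$. By Lemma~\ref{convex}(3), $\alpha$ is split by $e_j'$ together with the $e_l$, $l\ne i$. Minimality in the second index gives $v(g_{il}/g_{ij})+\beta(e_j')\ge\beta(e_l')$ for all $l$. By repeated use of Lemma~\ref{convex}(3), $\beta$ is split by $e_j'$ together with the vectors
\[
e_l'-(g_{il}/g_{ij})\,e_j'\in W_i\qquad(l\ne j).
\]
Thus $\alpha$ and $\beta$ are both direct sums of norms on $Fe_j'$ and $W_i$. Moreover $\alpha|_{W_i}$ lies in the apartment of $(e_l)_{l\ne i}$.

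By induction there is a finite list of bases of $W_i$, each splitting $\beta|_{W_i}$, whose apartments cover that apartment. The list depends on $\alpha$ only through $i$. Adjoining $e_j'$ gives finitely many bases that split $\beta$, one of which splits $\alpha$. Only finitely many pairs $(i,j)$ occur, so the lemma follows.
\end{proof}

For a set $C$, let $EC$ be the simplicial set with $p$-simplices $C^{p+1}$, where faces omit entries and degeneracies repeat them. It is acyclic when $C$ is nonempty. Define
\[
X=\bigcup_{\e}EA(\e),
\]
where $\e$ runs over the bases of $F^n$. A $p$-simplex of $X$ is a tuple $\bal=(\alpha_0,\dots,\alpha_p)$ of norms split by a common basis. We say that such a basis splits $\bal$.

\begin{prop}\label{acyclic}
$X$ is acyclic.
\end{prop}

\begin{proof}
Every chain lies in $EA_1\cup\dots\cup EA_N$ for finitely many apartments $A_i$. It suffices to enlarge this union to an acyclic subcomplex of $X$.

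Fix a norm $\beta$. By Lemma~\ref{cover} there are apartments $B_1,\dots,B_M$, all containing $\beta$, whose union contains every $A_i$. The complex $K_0=\bigcup_jEB_j$ is acyclic, since prefixing $\beta$ to a simplex is a contracting homotopy. Put $K_i=K_{i-1}\cup EA_i$. Then
\[
K_{i-1}\cap EA_i=\bigcup_C EC,
\]
where $C$ runs over the sets $A_i\cap B_j$ and the sets $A_i\cap A_l$ with $l<i$.

These sets $C$ are finitely many closed convex polyhedra covering $A_i\cong\R^n$. They are subcomplexes of a common triangulation of $\R^n$. The cover of $\R^n$ by the $C$ and the cover of $K_{i-1}\cap EA_i$ by the $EC$ have the same nerve. In both covers all nonempty intersections are acyclic. By the nerve theorem \cite[VII.4.4]{Br}, $K_{i-1}\cap EA_i$ has the homology of $\R^n$. By Mayer--Vietoris and induction, every $K_i$ is acyclic.
\end{proof}

\subsection{Block determinants}
Let $\bal=(\alpha_0,\dots,\alpha_p)\in X_p$. The \emph{type} of a nonzero vector $e$ is the class of $(\alpha_0(e),\dots,\alpha_p(e))$ in $\R^{p+1}/\R(1,\dots,1)$.

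Suppose $\bal'$ is obtained from $\bal$ by a simplicial operator. Then every basis that splits $\bal$ also splits $\bal'$. The type $\lambda$ of a vector for $\bal$ determines its type $\mu$ for $\bal'$, and we write $\lambda\mapsto\mu$.

\begin{lem}\label{blocks}
Let $\e$ and $\e'$ split $\bal$, with $e_j'=\sum_i g_{ij}e_i$. For each type $\lambda$, the two bases contain the same number of vectors of type $\lambda$. If $\lambda$ occurs, the submatrix $g_\lambda$ of $g$ formed by the rows and columns of type $\lambda$ is invertible. The elements
\[
\Delta_\lambda(\e,\e')=\chi(\det g_\lambda)\in\Q^S
\]
have the following properties.
\begin{enumerate}
\item If $\e''$ also splits $\bal$, then $\Delta_\lambda(\e,\e'')=\Delta_\lambda(\e,\e')+\Delta_\lambda(\e',\e'')$.
\item If $\bal'$ is obtained from $\bal$ by a simplicial operator and $\mu$ occurs as a type for $\bal'$, then $\Delta_\mu(\e,\e')=\sum_{\lambda\mapsto\mu}\Delta_\lambda(\e,\e')$.
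\end{enumerate}
\end{lem}

\begin{proof}
Let $c_i$ be the average of $\alpha_0(e_i),\dots,\alpha_p(e_i)$, and define $c_j'$ in the same way. By Lemma~\ref{convex}(2), $v(g_{ij})\ge\max_l\big(\alpha_l(e_j')-\alpha_l(e_i)\big)$. The maximum of finitely many numbers exceeds their average unless they are all equal. Hence
\begin{equation}\label{strict}
v(g_{ij})\ge c_j'-c_i,\quad\text{with strict inequality if $e_i$ and $e'_j$ have different types.}
\end{equation}
Averaging the determinant formula of Lemma~\ref{convex}(2) gives $v(\det g)=\sum_j c_j'-\sum_i c_i$.

Expand $\det g$ as a sum over permutations. By \eqref{strict}, a term that matches two vectors of different types has valuation greater than $v(\det g)$. So some term matches only vectors of equal type, which proves the first assertion. The sum of all such terms is $\pm\prod_\lambda\det g_\lambda$, and it must have valuation $v(\det g)$. Put
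\[
w_\lambda=\sum_{e_j'\text{ of type }\lambda}c_j'\ -\sum_{e_i\text{ of type }\lambda}c_i .
\]
Then $v(\det g_\lambda)\ge w_\lambda$ by \eqref{strict}, and $\sum_\lambda w_\lambda=v(\det g)$. Therefore
\begin{equation}\label{vdet}
v(\det g_\lambda)=w_\lambda\qquad\text{for every }\lambda .
\end{equation}
In particular $g_\lambda$ is invertible.

(1) Let $g'$ be the matrix expressing $\e''$ in terms of $\e'$, and let $c''_l$ be the averages for $\e''$. The matrix expressing $\e''$ in terms of $\e$ is $gg'$. The $(i,l)$ entries of both $(gg')_\lambda$ and $g_\lambda g'_\lambda$ have valuation at least $c''_l-c_i$. Their difference is the sum of $g_{ij}g'_{jl}$ over the $e_j'$ not of type $\lambda$, so it has valuation greater than $c''_l-c_i$. By \eqref{vdet}, the two determinants differ by an element of valuation greater than $v(\det g_\lambda\det g'_\lambda)$. Their ratio therefore lies in $U$, where $\chi$ vanishes.

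(2) Expand $\det g_\mu$, still using the types and averages for $\bal$. By \eqref{strict}, it differs from $\pm\prod_{\lambda\mapsto\mu}\det g_\lambda$ by terms of valuation greater than $\sum_{\lambda\mapsto\mu}w_\lambda$. By \eqref{vdet}, the ratio of the two lies in $U$.
\end{proof}

For a simplex $\bal$, let $L(\bal)$ be the set of functions $\ell(\e,\lambda)\in\Q^S$, defined for the bases $\e$ that split $\bal$ and the types $\lambda$ that occur in them, such that
\begin{equation}\label{torsor}
\ell(\e',\lambda)=\ell(\e,\lambda)+\Delta_\lambda(\e,\e').
\end{equation}
By Lemma~\ref{blocks}(1), the values at one basis can be prescribed freely, and they determine $\ell$. So $L(\bal)$ is nonempty. If $\bal'$ is obtained from $\bal$ by a simplicial operator, define a map $L(\bal)\to L(\bal')$, $\ell\mapsto\ell'$, by
\begin{equation}\label{restrict}
\ell'(\e,\mu)=\sum_{\lambda\mapsto\mu}\ell(\e,\lambda)\qquad\text{for $\e$ splitting $\bal$.}
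\end{equation}
By Lemma~\ref{blocks}(2), the resulting $\ell'$ does not depend on $\e$. These maps are compatible with composition. We obtain a bisimplicial set whose $(p,q)$-simplices are the tuples
\[
(\bal;\ell_0,\dots,\ell_q),\qquad\bal\in X_p,\quad \ell_0,\dots,\ell_q\in L(\bal).
\]
Let $\widetilde X$ be its diagonal. For fixed $p$, the bisimplicial set is $\coprod_{\bal\in X_p}EL(\bal)$, a disjoint union of acyclic simplicial sets indexed by $X_p$. So its total complex has the homology of $X$. By the Eilenberg--Zilber theorem \cite[8.5.1]{Wei} and Proposition~\ref{acyclic}, \emph{$\widetilde X$ is acyclic}.

The group $G=\GL_n(F)$ acts on $\widetilde X$ by
\[
(g\alpha)(w)=\alpha(g^{-1}w),\qquad (g\ell)(\e,\lambda)=\ell(g^{-1}\e,\lambda).
\]

\subsection{Proof of Theorem~\ref{ext}}
\emph{Step 1: a form on each simplex.}
Let $x=(\bal;\ell_0,\dots,\ell_p)$ be a $p$-simplex of $\widetilde X$. Choose a basis $\e$ that splits $\bal$. Choose $\eta_{l,i}\in\Q^S$, for $0\le l\le p$ and $1\le i\le n$, such that
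\[
\sum_{e_i\text{ of type }\lambda}\eta_{l,i}=\ell_l(\e,\lambda)\qquad\text{for all $l$ and $\lambda$.}
\]
On the standard $p$-simplex, with barycentric coordinates $s_0,\dots,s_p$, define vector-valued constant $1$-forms
\[
\Theta_i=\sum_{l=0}^p\varphi(\alpha_l(e_i))\,ds_l,\qquad Y_i=\sum_{l=0}^p\eta_{l,i}\,ds_l .
\]
Let $\omega_x=f(\Theta,Y)$ be the constant $d$-form obtained by substituting their components for the $\theta_i^\nu$ and $y_i^a$.

\smallskip
\emph{Step 2: $\omega_x$ is independent of the choices.}
Since $\sum_l ds_l=0$, the form $\Theta_i$ depends only on the type of $e_i$. If $e_i$ and $e_j$ have the same type, with $i\neq j$, then $\Theta_i=\Theta_j$. By admissibility we may then replace $(Y_i,Y_j)$ by $(Y_i+Y_j,0)$ without changing $f(\Theta,Y)$. Repeating this shows that $f(\Theta,Y)$ depends on the $Y_i$ only through the sums
\[
\sum_{e_i\text{ of type }\lambda}Y_i=\sum_l\ell_l(\e,\lambda)\,ds_l .
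\]
These sums do not involve the $\eta_{l,i}$. They do not depend on $\e$ either, by \eqref{torsor} and $\sum_l ds_l=0$. Finally, by Lemma~\ref{blocks}, a change of $\e$ only permutes the list of types, and $f$ is symmetric.

\smallskip
\emph{Step 3: the cocycle.}
By \eqref{restrict}, choices made for $x$ restrict to valid choices for each face of $x$. So the forms $\omega_x$ are compatible with faces. Using the basis $g\e$ for $gx$ shows that $\omega_{gx}=\omega_x$. The forms are constant, hence closed. By Stokes' theorem,
\[
x\longmapsto(-1)^d\int\omega_x\qquad(x\in\widetilde X_d)
\]
is a $G$-invariant cocycle with values in $\Q$.

The rational chain complex $C_*(\widetilde X)$ is a resolution of $\Q$ by $G$-modules, and $C_*(EG)$ is a free resolution. So there is an augmentation-preserving $G$-chain map $C_*(EG)\to C_*(\widetilde X)$. Pulling back the cocycle gives a class in $H^d(G;\Q)$. Let $I_f$ be evaluation against this class.

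\smallskip
\emph{Step 4: restriction to the torus.}
Any two augmentation-preserving $T_n$-chain maps $C_*(ET_n)\to C_*(\widetilde X)$ are equivariantly homotopic. So we may use any one of them to compute $I_f$ on toral classes.

Let $\e$ be the standard basis. Send $(g_0,\dots,g_p)\in ET_n$, where $g_l=\diag(g_{l,1},\dots,g_{l,n})$, to the simplex $(\bal;\ell_0,\dots,\ell_p)$ with $\alpha_l\in A(\e)$ and
\[
\alpha_l(e_i)=-v(g_{l,i}),\qquad \ell_l(\e,\lambda)=-\sum_{e_i\text{ of type }\lambda}\chi(g_{l,i}).
\]
This map is simplicial by \eqref{restrict} and $T_n$-equivariant by \eqref{torsor}. On this simplex we may take $\eta_{l,i}=-\chi(g_{l,i})$. Each generator $\psi$ of $\Lambda$ is then replaced by the form $-\sum_l\psi(g_l)\,ds_l$.

Let $x_1,\dots,x_d\in T_n$, and consider the simplex $(1,x_1,x_1x_2,\dots,x_1\cdots x_d)$. A monomial $\psi_1\cdots\psi_d$ contributes $\frac1{d!}\det(\psi_i(x_j))$ to the value of the cocycle on it. The class $x_1\wedge\dots\wedge x_d$ is represented by the alternating sum of such simplices over the $d!$ orderings of the $x_j$. So the value of the cocycle on this class is $\langle f,x_1\wedge\dots\wedge x_d\rangle$. The theorem follows by multilinearity. \qed

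\section{Proof of Theorem~\ref{A}}\label{nonzero}

Let $F$, $n$ and $d$ be as in Theorem~\ref{A}. Put
\[
q=\min\{\delta(F)-1,\ n-2\},\qquad r=\max\{q,1\},\qquad m=d-2n+q+3 .
\]
The hypothesis on $d$ says that $d\ge2n-q$, that is, $m\ge3$. Note that $q\ge1$ when $n\ge3$.

\subsection{The valuation}
Let $k\subset F$ be $\Q$ in characteristic zero, and a rational function field $\F_p(s)$ in characteristic $p$. Let $\mathcal B$ be a transcendence basis of $F$ over $k$. It has at least $r$ elements. Choose distinct $t_1,\dots,t_r\in\mathcal B$, and real numbers $\gamma_1,\dots,\gamma_r$ that are linearly independent over $\Q$.

Give $k(\mathcal B)$ the monomial valuation that is trivial on $k(\mathcal B\smallsetminus\{t_1,\dots,t_r\})$ and has $v(t_\nu)=\gamma_\nu$. Extend it to a real-valued valuation of the algebraic extension $F$. Choose $\Q$-linear maps $\varphi^\nu\colon\R\to\Q$ with $\varphi^\nu(\gamma_\nu)=1$ and $\varphi^\nu(\gamma_{\nu'})=0$ for $\nu'\ne\nu$.

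Let $\mathcal P\subset k^\times$ be the set of prime numbers if $k=\Q$, and the set of monic irreducible polynomials if $k=\F_p(s)$. It is infinite. The set $\mathcal P\cup\{t_1,\dots,t_r\}$ is a basis of a free abelian subgroup of $F^\times$. This subgroup meets $U$ trivially: its elements of valuation zero lie in $k^\times$, and $v$ is trivial on $k$. Since $\Q$ is divisible, for each $a\in\mathcal P$ there is a homomorphism $\chi^a\colon F^\times/U\to\Q$ that is $1$ on $a$ and $0$ on all other elements of $\mathcal P\cup\{t_1,\dots,t_r\}$.

\subsection{The homology class}
Let $J=\{q+3,\dots,n\}$, which is empty if $q=n-2$. Choose distinct elements $a_1,\dots,a_m$ and $b_l$ $(l\in J)$ of $\mathcal P$, and let $S$ be the set of these elements. Let $\tau$ be the class \eqref{tau} with $t=t_1$. Define
\begin{equation}\label{xi}
\xi=\tau\cdot\kappa(t_1)\cdots\kappa(t_q)\cdot\prod_{l\in J}\kappa(t_1,b_l).
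\end{equation}
Its rank is $2+q+|J|=n$, and its degree is $m+1+q+2|J|=d$. By Corollary~\ref{taudies}, $\sigma\xi=0$. We must show that $\xi\ne0$.

Put $\nu(l)=l-2$ for $3\le l\le q+2$, and $\nu(l)=1$ for $l\in\{2\}\cup J$. Up to sign, $\xi$ is the image of $\zeta'\wedge\zeta''\in H_d(T_n)$, where
\begin{align*}
\zeta'&=h(a_1)\wedge h(a_2)\wedge h(a_3)\wedge u(a_4)\wedge\dots\wedge u(a_m)\wedge\bigwedge_{l\in J}\eps_l(b_l),\\
\zeta''&=h(t_1)\wedge\bigwedge_{l=3}^n\eps_l(t_{\nu(l)}).
\end{align*}
Here and below, products are taken in increasing order of $l$.

\subsection{The cohomology class}
In $\Lambda$ define
\[
P=y_2^{a_1}\,y_1^{a_2}y_1^{a_3}\cdots y_1^{a_m}\prod_{l\in J}y_l^{b_l},\qquad
Q=\prod_{l=2}^n\big(\theta_l^{\nu(l)}-\theta_1^{\nu(l)}\big),\qquad
f=\sum_{w\in\mathfrak S_n}w(PQ).
\]
The superscripts are indices, not exponents. The degree of $f$ is $m+|J|+n-1=d$.

\begin{lem}\label{adm}
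The element $f$ is admissible.
\end{lem}

\begin{proof}
We first claim that, for all $i\neq j$, the image of $PQ$ in $\Lambda_{ij}$ has total degree at most one in the variables $y_i^a,y_j^a$ $(a\in S)$. There are three cases.
\begin{itemize}
\item If $1\in\{i,j\}$, then a factor of $Q$ becomes zero.
\item If $i,j\in\{2\}\cup J$, then two degree-one factors of $Q$ become equal, so $Q$ becomes zero.
\item Otherwise one of $i,j$ lies in $\{3,\dots,q+2\}$, and so does not occur as a lower index in $P$. The other is not $1$, so it occurs at most once.
\end{itemize}
Since the claim holds for every pair, it also holds for each $w(PQ)$, and hence for $f$. So the image of $f$ in $\Lambda_{ij}$ can be written uniquely as
\[
R+\sum_{a\in S}\big(y_i^aR_a+y_j^aR_a'\big),
\]
where $R,R_a,R'_a$ involve no $y$ with lower index $i$ or $j$. The transposition $(i\,j)$ acts on $\Lambda_{ij}$. It fixes $R$, $R_a$, $R_a'$ and the image of $f$. Hence $R_a=R_a'$ for all $a$, as required.
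\end{proof}

\begin{lem}\label{four}
$\langle f,\ \zeta'\wedge\zeta''\rangle=4$.
\end{lem}

\begin{proof}
The $\theta_i^\nu$ vanish on the factors of $\zeta'$, and the $y_i^a$ vanish on the factors of $\zeta''$. So the contribution of $w\in\mathfrak S_n$ is $\langle wP,\zeta'\rangle\,\langle wQ,\zeta''\rangle$.

The matrix that computes $\langle wP,\zeta'\rangle$ is diagonal. Its determinant is zero unless $w$ preserves $\{1,2\}$ and fixes each element of $J$. In that case
\[
\langle wP,\zeta'\rangle=h_{w(2)},\qquad\text{where } h_1=1,\ h_2=-1 .
\]
Assume that $w$ is of this kind, and let $4\le l\le q+2$. The element $t_{l-2}$ occurs in $\zeta''$ only in the factor $\eps_l(t_{l-2})$. So the factor $\theta^{l-2}_{w(l)}-\theta^{l-2}_{w(1)}$ of $wQ$ vanishes on every factor of $\zeta''$ unless $w(l)=l$. A permutation with nonzero contribution therefore preserves $\{1,2\}$ and fixes every $l\ge4$. It is the identity or $(1\,2)$.

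For these two permutations, the first factor $\theta^1_{w(2)}-\theta^1_{w(1)}$ of $wQ$ takes the value $h_{w(2)}-h_{w(1)}=2h_{w(2)}$ on $h(t_1)$. It vanishes on the other factors of $\zeta''$. The complementary submatrix is the identity. Thus $\langle wQ,\zeta''\rangle=2h_{w(2)}$, and each of the two permutations contributes $2h_{w(2)}^2=2$.
\end{proof}

\subsection{Conclusion}
By Theorem~\ref{ext} and the two lemmas, $I_f(\xi)=\pm4$. So $\xi$ is a nonzero element of $\ker\sigma_{n,d}$. The example in the introduction is the case $n=2$, $m=3$, $(a_1,a_2,a_3)=(2,3,5)$, with $\mathcal B$ chosen to contain $t_1=t$.

It remains to find the dimension of the kernel. It is at most $|F|$, because the bar complex has this dimension. Repeat the construction with infinitely many pairwise disjoint sets $S\subset\mathcal P$. The variables $y_i^a$ belonging to one set vanish on all factors of the class built from another set. So each functional kills all the other classes, and the classes are linearly independent. This finishes the proof if $F$ is countable.

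If $F$ is uncountable, then $\mathcal B$ contains $|F|$ pairwise disjoint $r$-element subsets. Repeat the construction for each of them. The valuation attached to one subset is trivial on $k$ and on the other subsets. So its variables $\theta_i^\nu$ vanish on all factors of the other classes. Again the classes are linearly independent. \qed

\section{Consequences}

\begin{proof}[Proof of Theorem~\ref{B}]
(i) If $\delta(F)\ge2$, then $\sigma_{2,4}$ is not injective by Theorem~\ref{A}. Suppose that $\delta(F)\le1$. Group homology commutes with directed unions, and directed colimits preserve injectivity. In characteristic zero, $F$ is a directed union of number fields, and \cite[Corollary 7.6]{BY} applies.

In characteristic $p$, $F$ is a directed union of finite fields or of global function fields. Finite groups are rationally acyclic, so by (F3) we have $H_j(\SL_n(F))=0$ for $j>0$ in both cases. The determinant then induces isomorphisms $H_*(\GL_n(F))\cong H_*(F^\times)$ that are compatible with stabilization.

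(ii) The map is injective for $n=1$ by the determinant, for $d\le n$ by \cite{Su}, and for $d=n+1$ by \cite{GKRW}. Theorem~\ref{A} covers every other case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
In the notation of Section~\ref{nonzero}, we have $q=n-2$ and $J=\varnothing$. Put $\tau_0=\tau$ and $\tau_j=D_{t_j}\tau_{j-1}$ for $1\le j\le q$. These are toral classes of $\GL_2(F)$, and $\tau_q$ has degree $d$. We claim that
\[
\sigma^j\tau_j=(-1)^j\,j!\;\kappa(t_j)\cdots\kappa(t_1)\,\tau .
\]
This is trivial for $j=0$. If it holds for $j-1$, then $\sigma^j\tau_{j-1}=0$, because $\sigma\tau=0$. Applying $D_{t_j}$ and using \eqref{leibniz} gives
\[
j\,\kappa(t_j)\,\sigma^{j-1}\tau_{j-1}+\sigma^j\tau_j=0,
\]
which proves the claim for $j$.

Thus the image of $\tau_q$ in $H_d(\GL_n(F))$ is $\pm q!\,\xi$, with $\xi$ as in \eqref{xi}. We showed that $\xi\ne0$ and $\sigma\xi=0$.
\end{proof}

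\begin{cor}\label{SL}
Let $n\ge2$, and let $F$ be algebraically closed with $\delta(F)\ge\max\{2,n-1\}$. Then $H_{n+2}(\SL_n(F))\to H_{n+2}(\SL_{n+1}(F))$ is not injective.
\end{cor}

\begin{proof}
Multiplication $F^\times\times\SL_n(F)\to\GL_n(F)$ is surjective, so $\GL_n(F)$ acts trivially on $H_*(\SL_n(F))$. The Hochschild--Serre spectral sequence of the determinant therefore has
\[
E^2_{i,j}=H_i(F^\times)\otimes H_j(\SL_n(F)).
\]
The spectral sequence of the product $F^\times\times\SL_n(F)$ maps to it. This map is an isomorphism on $E^2$, since the $n$-th power map of $F^\times$ induces an isomorphism on rational homology. So the spectral sequence degenerates. In particular $H_j(\SL_n(F))$ injects into $H_j(\GL_n(F))$.

By \cite{Su,GKRW}, it follows that stabilization for $\SL_n(F)$ is injective in degrees $j\le n+1$. Suppose it were also injective in degree $n+2$. Then $\sigma_{n,n+2}$ would be injective on the associated graded of the Hochschild--Serre filtration, and hence injective. This contradicts Theorem~\ref{A}.
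\end{proof}

\end{document}
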